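\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{que}{Question}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\DD{\mathbb D}
\def\AN{\mathbb A}
\def\SP{\mathbb S}
\begin{document}

\title{Ribbon twisted Whitehead doubles of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a fibered knot and let $n\neq0$.
We prove that the $n$-twisted positive Whitehead double of $K$ is homotopy ribbon if and only if $n=m(m+1)$ and the monodromy of $K$ compresses to that of the torus knot $T_{m,m+1}$.
Thus Casson's construction accounts for all such doubles, and Kauffman's conjecture on surgery curves holds for them in its homotopy ribbon form.
These doubles are not fibered, so the loop theorem of Casson and Gordon does not apply to them.
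We replace it by a planarity theorem for a transversely affine foliation of the zero surgery.
\end{abstract}
\maketitle

\section{Introduction and results.}
\subsection{Twisted Whitehead doubles and their sliceness.}
Write $D_+(K,n)$ for the Whitehead double of a knot $K\subset S^3$ with $n$ twists and a positive clasp.
If it is slice, then Matsumoto's manifold $M_n(T_{2,3},K)=S^3_1(D_+(K,n))$ bounds a contractible 4-manifold, and the double branched cover bounds a rational 4-ball.
Tange \cite{Ta} studied both consequences and showed that the second does not imply sliceness.
The problem behind that work is to decide for which pairs $(K,n)$ the double bounds a disk.

The Alexander polynomial of the double is
\begin{equation}\label{alex}
1-n(t-2+t^{-1}),
\end{equation}
so the Fox--Milnor condition forces $n=m(m+1)$ with $m\ge0$.
In that case the genus one Seifert surface carries two essential curves of self-linking zero.
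These {\it surgery curves} have the knot type $K\#-T_{m,m+1}$, where $T_{0,1}$ and $T_{1,2}$ mean the unknot $U$ (see \cite{Ka,Co}).
If this knot is slice or ribbon, then so is the double.
Taking $K=T_{m,m+1}$ gives Casson's example $D_+(T_{2,3},6)$ and its relatives.

Kauffman \cite{Ka} conjectured that every genus one slice knot has a slice surgery curve.
For $n=0$ this is Problem~1.38 of \cite{K}.
Cochran and Davis \cite{CD} disproved the general conjecture, with knots which are not Whitehead doubles.
Table~\ref{known} lists the earlier work closest to ours.
The obstructions in it restrict invariants of $K$, but they do not produce a disk for a surgery curve.

\begin{table}[htbp]
\begin{tabular}{|l|p{3.2in}|}\hline
Casson--Gordon \cite{CG1}&$D_+(U,n)$ is slice only for $n=0,2$.\\\hline
Freedman \cite{FQ}&Every $D_+(K,0)$ bounds a locally flat disk with group $\Z$.\\\hline
Cooper (see \cite{GL})&If the double is slice and $n\ne0$, certain sums of signatures of a surgery curve vanish.\\\hline
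Kim \cite{Ki}&For fixed $K$, only finitely many doubles are slice.\\\hline
Hedden \cite{He}&A smoothly slice double has $n\ge2\tau(K)$.\\\hline
Collins \cite{Co}&Signature obstructions for doubles of torus knots.\\\hline
Gilmer--Livingston \cite{GL}&Cooper's conditions do not force a surgery curve to be algebraically slice.\\\hline
\end{tabular}
\caption{Earlier results on the sliceness of $D_+(K,n)$.}\label{known}
\end{table}

\subsection{The classification for fibered companions.}
A locally flat disk $\Delta\subset B^4$ is {\it homotopy ribbon} if $\pi_1(S^3-\partial\Delta)\to\pi_1(B^4-\Delta)$ is onto.
A knot is homotopy ribbon if it bounds such a disk.
Ribbon knots are homotopy ribbon.

For fibered knots we write $K'\le_hK$ if the monodromy of $K$ extends over a compression body, as the identity on the vertical boundary, and restricts to the monodromy of $K'$ on the interior boundary.
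Equivalently, there is a smooth concordance in a homotopy $S^3\times I$ whose exterior is built from that of $K'$ with 1- and 2-handles (\cite{CG2}; see \cite[Theorem~1.7]{AR}).

\begin{thm}\label{main}
Let $K$ be a fibered knot in $S^3$ and let $n\ne0$.
The following are equivalent.
\begin{enumerate}
\item $D_+(K,n)$ is homotopy ribbon.
\item $n=m(m+1)$ for some $m\ge1$, and $T_{m,m+1}\le_hK$.
\item $n=m(m+1)$ for some $m\ge1$, and $K\#-T_{m,m+1}$ is homotopy ribbon.
\item $D_+(K,n)$ bounds a smooth disk in a homotopy 4-ball whose exterior has only handles of index at most two.
\end{enumerate}
\end{thm}

Mirroring gives the classification for the negative clasp.
The hypothesis $n\ne0$ is necessary, since by Freedman's theorem (1) holds for every untwisted double.
Condition (2) can be decided by the algorithm of Agol and Ren \cite{AR}.

For a large class of companions we obtain a complete list of the ribbon doubles in the standard 4-ball.

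\begin{cor}\label{lspace}
Let $K$ be a fibered knot with $\tau(K)=g(K)>0$, such as a non-trivial positive L-space knot or positive braid knot.
Let $n$ be any integer.
Then $D_+(K,n)$ is ribbon if and only if $(K,n)=(T_{m,m+1},m(m+1))$ for some $m\ge2$.
\end{cor}
\begin{proof}
The listed doubles are ribbon by Casson's construction.
Conversely, suppose that $D_+(K,n)$ is ribbon.
Then $n\ne0$ by \cite{He}, so $T_{m,m+1}\le_hK$.
Since $\tau$ is invariant under concordance in a homotopy $S^3\times I$ \cite{OS}, these two knots have the same genus.
Hence the compression body is a product.
\end{proof}

Here are two examples.
First, let $K$ be the sum of the $(2,1)$-cable of $T_{2,3}$ with $-T_{2,3}$.
Its signature function is $\sigma_{T_{2,3}}(\omega^2)-\sigma_{T_{2,3}}(\omega)$, so Cooper's sums for $D_+(K,2)$ telescope to zero.
Since $K$ is fibered and has non-zero signature, Theorem~\ref{main} shows that $D_+(K,2)$ is not ribbon.

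Second, let $K$ be the $(2,1)$-cable of the figure-eight knot.
It is rationally slice, so $\Sigma_2(D_+(K,2))=S^3_{9/2}(K\#K^r)$ bounds a rational 4-ball.
It is not homotopy ribbon \cite{Mi}, so neither is $D_+(K,2)$.

\subsection{A loop theorem without a fibration.}
For $n\ge2$ the polynomial (\ref{alex}) is not monic, so the double is not fibered.
The next theorem is our substitute for the loop theorem of \cite{CG2}.

\begin{thm}\label{planar}
Let $K$ be fibered and $n\ne0$.
Let $W$ be the exterior of a homotopy ribbon disk for $D_+(K,n)$, and put $G=\pi_1(W)$.
\begin{enumerate}
\item $W$ is aspherical, and $G$ has cohomological dimension at most two.
\item The boundary of the universal cover of $W$ is a product $S\times\R$, where $S$ is a planar surface.
The projection to $\R$ is equivariant for an affine action of $G$.
\end{enumerate}
\end{thm}

We prove this in Section~\ref{secplanar}.
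In Section~\ref{seccomp} we use planarity to compress the pieces of $\partial W$ until they inject into $G$, and we show that injectivity survives gluing.
Since $G$ contains no closed aspherical 3-manifold group, everything must compress away.
Section~\ref{secproof} shows that this happens only in Casson's configuration.

Several of the ideas have precedents.
Transversely affine foliations of 3-manifolds appear in \cite{Ha}.
Kochloukova \cite{Ko} used the Novikov ring of a homomorphism to $\Z$ to prove asphericity, and F{\o}lner sets are used in \cite{AOP} to prove stable finiteness.
Compressions of reducible homeomorphisms of compact surfaces are analyzed in \cite{Bo,Mi,AR}.
Proposition~\ref{glue} plays the role of that analysis for the surface $S$, which has no monodromy.

Theorem~\ref{main} does not settle the untwisted problem, and it says nothing about slice disks which are not homotopy ribbon.
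If the slice-ribbon conjecture holds, then (2) is also necessary for smooth sliceness.

\begin{que}
Are conditions (1) and (3) of Theorem~\ref{main} equivalent when $K$ is not fibered?
\end{que}

\section{Planarity in the universal cover of the disk exterior.}\label{secplanar}
From now on $K$, $n$, $W$ and $G$ are as in Theorem~\ref{planar}.
Thus $n=m(m+1)$ with $m\ge1$.
The boundary of $W$ is $M=S^3_0(D_+(K,n))$, and $\pi_1(M)\to G$ is onto.
Let $\ell:G\to\Z$ be the abelianization and $\Gamma$ its kernel.
We write $E(K)$ for the exterior of $K$, with meridian $\mu$ and longitude $\lambda$.

\subsection{The zero surgery.}
We have $M=N\cup E(K)$, where $N$ is the zero surgery on one component of the Whitehead link in the exterior of the other.

Zero surgery on two of the Borromean rings turns the exterior of the third into (punctured torus)$\times S^1$.
Changing one of the two framings to $\pm1$ gives $N$.
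Hence $N$ is the punctured torus bundle whose monodromy is a single Dehn twist along a non-separating curve $\gamma$.
The boundary of its fiber is $\mu$, and the circle direction on $\partial N$ is
$$f=\lambda+n\mu.$$

The torus $\Theta=\gamma\times S^1$ is non-separating.
It cuts $N$ into $Q=P\times S^1$, where $P$ is a pair of pants and the circle factor is $f$.
The circle directions on the two sides of $\Theta$ differ by $\gamma$.
So the infinite cyclic cover $M_\infty$ is a chain of copies $B_i$ of $Q\cup E(K)$, with $B_i\cap B_{i+1}=\Theta_i$.
Orienting $\gamma$ suitably, we have
\begin{equation}\label{rel}
f_{i+1}=f_i+\gamma_i\ \text{ in }H_1(\Theta_i),\qquad
f_i=n\mu_i\ \text{ in }H_1(B_i).
\end{equation}
In particular the $\mu_i$ generate $H_1(M_\infty)$.

The kernel of $H_1(M_\infty;\Q)\to H_1(\Gamma;\Q)$ is half-dimensional.
Hence there is a homomorphism $\xi:\Gamma\to\Q$ with $\xi(\mu_i)=\theta^i$, where $\theta$ is a root of (\ref{alex}).
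After reversing the chain and $\gamma$ if necessary, $\theta=(m+1)/m$.
Then (\ref{rel}) gives
\begin{equation}\label{values}
\xi(f_0)=m(m+1),\qquad \xi(\gamma_0)=m+1,\qquad \xi(\gamma_{-1})=m.
\end{equation}
Choose $t\in G$ which shifts the chain by one, and normalize $\ell(t)=1$.
We let $G$ act on $\R$ by $t\cdot s=\theta s$, and by $g\cdot s=s+\xi(g)$ for $g\in\Gamma$.

\begin{defi}
Let $Y$ be a closed connected oriented 3-manifold with a homomorphism $\pi_1(Y)\to G$.
Let $\overline Y$ be the associated $G$-cover, which may be disconnected, and let $h:\overline Y\to\R$ be an equivariant submersion.

A {\rm block} is a component of $Y$ cut along some (possibly no) disjoint tori transverse to the level sets of $h$, whose fundamental group maps into $\Gamma$.
We call $(Y,h)$ a {\rm model} if $Y$ can be cut into blocks.
It is a {\rm planar model} if, in addition, every component of $S=h^{-1}(0)$ is planar.
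\end{defi}

On a block, $dh$ descends to a non-singular closed 1-form with rational periods.
Thus every block is a surface bundle over the circle, with fibration class a multiple of $\xi$.

Take a vector field on $Y$ which is transverse to the levels and tangent to the cutting tori, and rescale its lift so that $dh=1$ on it.
On each lift of a block it is invariant under a cocompact group, so it is complete.
Its flow identifies $\overline Y$ with $S\times\R$, and each flow line stays in one lift of a block.

\begin{lem}
$M$ is a model.
\end{lem}
\begin{proof}
On $E(K)$, the class $\xi$ is represented by the fibration of $K$.
On $Q$ it is represented by a circle-invariant closed form, which is non-singular because $\xi(f)\ne0$.
We may take both forms linear near the boundary tori.
Putting $\theta^i$ times these forms on $B_i$ gives a non-singular closed form on $M_\infty$, which $t$ multiplies by $\theta$.
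Let $h$ be a primitive on the connected cover $\overline M$.
Since $\theta\ne1$, we can add a constant to $h$ so that $h\circ t=\theta h$.
\end{proof}

\subsection{Novikov rings of the affine action.}
Let $R^\pm$ be the set of formal sums $\sum n_gg$, with $n_g\in\Z$ and $g\in G$, whose support satisfies two conditions:
\begin{itemize}
\item $\ell$ takes finitely many values on it;
\item for every $C$, it contains only finitely many $g$ with $\pm g\cdot0\le C$.
\end{itemize}
The formula $gg'\cdot0=\theta^{\ell(g)}(g'\cdot0)+g\cdot0$ shows that $R^+$ and $R^-$ are rings containing $\Z G$.
Let $R$ be either of them.

\begin{lem}\label{finite}
Let $A$ be an $r\times r$ matrix over $\Z G$.
If the map $v\mapsto vA$ of $R^r$ is onto, then it is injective.
\end{lem}
\begin{proof}
Let $G_0$ be the kernel of the action on $\R$, and put $\Lambda=G/G_0$.
This group is metabelian, hence amenable.
Order its elements $s\mapsto\theta^ks+b$ lexicographically by $(k,\pm b)$.
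The order is left invariant.
The support of a non-zero vector in $R^r$ has a least element in $\Lambda$, and it is finite over each element of $\Lambda$.

For a finite set $\Phi\subset\Lambda$, let $V_\Phi\subset\Z G^r$ consist of the vectors supported over $\Phi$.
It is a free left $\Z G_0$-module of rank $r|\Phi|$.
Let $\Omega\subset\Lambda$ be the image of the support of $A$, and put $\Phi'=\Phi\cup\Phi\Omega^{-1}$.
The part of $vA$ over $\Phi$ depends only on the part of $v$ over $\Phi'$.
So $A$ induces a $\Z G_0$-linear map $A_\Phi:V_{\Phi'}\to V_\Phi$, which is onto by hypothesis.

Suppose that $vA=0$ and $v\ne0$.
After a left translation, the least element of its support is $1$.
Let $v_0\in\Z G_0^r$ be the part of $v$ over $1$.
As a $1\times r$ matrix it has a von Neumann rank $\epsilon>0$ over $G_0$.

Choose a lift $g_\phi\in G$ of each $\phi\in\Phi$.
The parts of the vectors $g_\phi v$ over $\Phi'$ are the rows of a matrix $X$ over $\Z G_0$ with $XA_\Phi=0$.
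The columns of $X$ over $\Phi$ form a block triangular matrix with diagonal blocks $g_\phi v_0g_\phi^{-1}$.
Each of these has rank $\epsilon$, while $A_\Phi$ has rank $r|\Phi|$.
Therefore
$$\epsilon|\Phi|\le\operatorname{rank}X\le r(|\Phi'|-|\Phi|).$$
This fails for a sufficiently invariant F{\o}lner set $\Phi$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{planar}.}
Each of $Q$, $E(K)$, $\Theta$ and $\partial E(K)$ is a mapping torus.
Its chain complex over $R^\pm$ is the cone of a map $1-x\Psi$, where $\Psi$ has entries in $\Z[\ker\xi]$ and $x\in\Gamma$.
By using the monodromy or its inverse, we can arrange $\pm\xi(x)>0$.
Then the geometric series inverts $1-x\Psi$.
The Mayer--Vietoris sequence gives $H_*(M;R)=0$.

Since $\pi_1(M)\to G$ is onto, $H_j(W,M)$ vanishes for $j\le1$ with all local coefficients.
Hence $H_1(W;R)=0$.
By duality, $H^j(W)$ vanishes for $j\ge3$ with all local coefficients.

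Choose a finite complex homotopy equivalent to $W$, with one vertex and with an edge $\sigma$ representing $\mu$.
The complex $C_*(W,\sigma;\Z G)$ is zero in degree zero, has Euler characteristic zero, and has no cohomology above degree two with any coefficients.
So it is chain homotopy equivalent to a complex $A:\Z G^r\to\Z G^r$ in degrees two and one.

As $1-\mu$ is a unit of $R$, we have $H_*(W,\sigma;R)=H_*(W;R)$.
Thus $A$ is onto over $R$, and Lemma~\ref{finite} gives
\begin{equation}\label{acyclic}
H_*(W;R^\pm)=0.
\end{equation}
In particular $A$ is injective over $\Z G$.
So the universal cover $\widetilde W$ is contractible, which proves (1).

For (2) we have $\partial\widetilde W=\overline M=S\times\R$.
It suffices to show that any two closed curves $a,b$ in $S$ have intersection number zero.
We use locally finite chains in a finite CW model of $(W,M)$.

Let $z_+=a\times[0,\infty)$ and $z_-=a\times(-\infty,0]$, oriented so that $\partial z_\pm=\mp a$.
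These half-cylinders lie in finitely many lifts of blocks, and $h$ is proper on them.
Hence $z_\pm$ is a chain with coefficients in $R^\pm$.
Choose a finite 2-chain $c$ in $\widetilde W$ with $\partial c=a$.
By (\ref{acyclic}), the cycles $z_++c$ and $z_--c$ both bound locally finite chains.
So their sum $a\times\R$ is zero in $H_2^{\rm lf}(\widetilde W)$.

Since $H_3^{\rm lf}(\widetilde W,\overline M)\cong H^1(\widetilde W)=0$, the class of $a\times\R$ is already zero in $H_2^{\rm lf}(\overline M)$.
Its intersection number with $b$ is $\pm\,a\cdot b$, which therefore vanishes.
\hfill\qed

\section{Compressions of planar models.}\label{seccomp}
We call a connected part of a model {\it injective} if its fundamental group embeds in $G$.
By Theorem~\ref{planar}, $M$ is a planar model and $G$ is torsion free.
Moreover,
\begin{equation}\label{noembed}
\text{$G$ contains no closed aspherical 3-manifold group.}
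\end{equation}

\subsection{Compressing a block.}
Consider a block of a planar model $Y$, with fiber $F$.
Suppose that the monodromy extends over a compression body $C$ with exterior boundary $F$, whose 2-handles are attached along curves which die in $G$.
We {\it compress} the block by replacing it with the mapping torus of the interior boundary of $C$.

Every component of the result is again a planar model.
Indeed, attach the mapping torus of $C$ to $Y\times I$.
The group of this cobordism is the quotient of $\pi_1(Y)$ by the attaching curves, so the $G$-cover and $h$ extend over it.
The new level surface comes from $S$ by surgery along a locally finite family of disjoint circles and deletion of spheres.
These operations preserve planarity.

For example, let a torus be transverse to the levels and not injective.
Since $G$ is torsion free, the slope on which $\xi$ vanishes dies in $G$.
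Compressing a neighborhood of the torus cuts $Y$ along it and fills both sides along that slope.

\begin{prop}\label{companion}
There is a fibered knot $K'\le_hK$ in $S^3$ such that $M'=N\cup E(K')$ is a planar model in which $E(K')$ is injective.
The gluing still satisfies $f=\lambda+n\mu$.
\end{prop}
\begin{proof}
Let $F$ be the fiber of $K$, and let $\mathcal K$ be the kernel of $\pi_1(F)\to G$.
The corresponding regular cover of $F$ is a subsurface of $S$, so it is planar.
Maskit's planarity theorem \cite{Ma} says that $\mathcal K$ is then normally generated by powers of finitely many disjoint simple closed curves.
As $G$ is torsion free, the curves themselves lie in $\mathcal K$.
They define a compression body $C$ with $\pi_1(C)=\pi_1(F)/\mathcal K$.
The monodromy preserves $\mathcal K$, so by Dehn's lemma it extends over $C$.

Each component of the interior boundary is $\pi_1$-injective in $C$, and hence injects into $G$.
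The same holds for the components of its mapping torus, because $\xi$ is non-zero on the stable letter.
By (\ref{noembed}), the interior boundary has no closed component.
So it is connected.

A compression of the monodromy of a fibered knot in $S^3$ to a connected surface gives the monodromy of another fibered knot in $S^3$.
This is \cite[Lemma~1.3]{Mi} combined with geometrization; see \cite[Section~2]{AR}.
We take this knot as $K'$.
The compression does not change $\mu$ or $\lambda$.
\end{proof}

A {\it Seifert block} will mean a block which is Seifert fibered over an orbifold of genus zero, with $\xi$ non-zero on the Seifert fiber.
Its fiber surface is a finite cyclic cover of the base.
We write $\DD(a_1,\dots,a_k)$, $\AN(a_1,\dots,a_k)$ and $\SP(a_1,\dots,a_k)$ for Seifert blocks over the disk, the annulus and the sphere with the indicated cone orders.
Orders equal to one are allowed.

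A simple closed curve in the base is {\it essential} if it bounds no disk with at most one cone point.
In particular, an essential curve may be parallel to the boundary.

\begin{lem}\label{seifert}
Let $Z$ be a Seifert block of a planar model, with hyperbolic or Euclidean base $O$.
If $Z$ is not injective, then the vertical torus over some essential curve in $O$ is not injective.
\end{lem}
\begin{proof}
Let $\mathcal K\neq1$ be the kernel of $\pi_1(Z)\to G$.
It lies in the group of the fiber surface, and so embeds in $\pi_1^{\rm orb}(O)$ as a normal subgroup.
Give $O$ a metric of constant curvature with geodesic boundary.
Then $\widetilde O/\mathcal K$ is a planar surface, on which $\pi_1^{\rm orb}(O)$ acts cocompactly by isometries.

Take a shortest non-contractible closed geodesic in this surface.
It is simple.
Two distinct translates of it cannot meet twice, for otherwise we could cut and paste to get a shorter one.
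By planarity they cannot meet once.
So its translates are equal or disjoint.

Its image in $O$ is therefore either a simple closed geodesic or an arc joining two cone points of order two.
In the first case take that geodesic, and in the second take the boundary of a neighborhood of the arc.
The curve is essential, and the group of its vertical torus meets $\mathcal K$ non-trivially.
\end{proof}

The torus in Lemma~\ref{seifert} is swept out by an invariant multicurve of the monodromy, so we may take it transverse to the levels.
Compressing it cuts $O$ along the curve and caps each side by a disk with one cone point.
The two new cone points have the same order $r\ge1$, namely the distance between the filling slope and the Seifert fiber.

\begin{lem}\label{sphere}
If $\SP(a,b,c)$ is a planar model, then one of $a,b,c$ is $1$ and the other two are equal.
\end{lem}
\begin{proof}
The base contains no essential curve.
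If it were hyperbolic or Euclidean, Lemma~\ref{seifert} would contradict (\ref{noembed}).
So the fiber surface is a sphere, and the base is its quotient by a cyclic group of rotations.
\end{proof}

\subsection{Gluing injective blocks.}
Each boundary torus of a Seifert or hyperbolic block has a {\it degeneracy slope}.
For a Seifert block it is the slope of the Seifert fiber.
For a hyperbolic block it is the slope of the closed boundary orbits of the suspension of the pseudo-Anosov monodromy.

We call a torus between two such blocks {\it good} if at least one of the following holds:
\begin{enumerate}
\item[(a)] its two degeneracy slopes are different;
\item[(b)] one block is hyperbolic, and the other is Seifert with hyperbolic base.
\end{enumerate}

\begin{prop}\label{glue}
Suppose that a planar model $Y$ is cut by a non-empty family of tori into blocks.
Suppose that each block is hyperbolic, or Seifert with hyperbolic base, except that one block may be $\DD(2,2)$.
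Cut $Y$ along any subfamily consisting of good tori.
Then some component of the result is not injective.
\end{prop}
\begin{proof}
Suppose that all components are injective.
Then so are all blocks.
The preimages of the tori cut $S$ along lines into regions, each of which is the universal cover of the fiber of a block.
Let $\mathcal G$ be the dual graph.
The regions over $\DD(2,2)$ are strips, and we regard them as edges rather than vertices.

The edges at a vertex are the boundary lines of a region, so they are cyclically ordered.
Since $\mathcal G$ is also the dual graph of $\overline Y=S\times\R$, the group $G$ acts on $\mathcal G$ and preserves these cyclic orders.
By a cycle we mean an embedded circle in $\mathcal G$.
Every cycle is represented by a closed curve in $S$ which crosses each of its regions in one arc.
By planarity, two such curves cannot cross exactly once.

The manifold $Y$ is aspherical, so $\mathcal G$ is not a forest, by (\ref{noembed}).
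Let $c$ be a shortest cycle and $k$ its length.
The lifts of the injective components are simply connected.
Hence $c$ contains an edge $e=uv$ over a good torus.
Let $x$ and $y$ be the other edges of $c$ at $u$ and at $v$.

Let $L\cong\Z^2$ be the stabilizer of the oriented edge $e$, and let $d$ generate $L\cap\ker\xi$.
Then $d$ translates the line $e$.
Order the remaining boundary lines of $u$, and those of $v$, by their position along $e$, so that $d$ increases both orders.
In particular $dx\ne x$ and $dy\neq y$, which rules out $k=1$.

The group $L$ preserves both orders, and $d$ acts cofinally.
We obtain translation numbers
$$\rho_u,\rho_v:L\to\R,\qquad\rho_u(d)=\rho_v(d)=1.$$
These are homomorphisms whose kernels are the degeneracy slopes of the blocks under $u$ and $v$.
An element with $\rho_u(g)>0$ moves every remaining line of $u$ upward, and similarly for $v$.

\medskip
{\bf The case (a).}
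We have $\rho_u\ne\rho_v$.
This needs comment only when $e$ is a strip.
In that case a singular fiber of $\DD(2,2)$ exchanges $u$ and $v$, inverts $d$, and commutes with the regular fiber $f'$.
Hence $\rho_v(f')=-\rho_u(f')$, and this number is non-zero by (a).

Choose $g\in L$ with $\rho_u(g)>0>\rho_v(g)$.
Then $gx>x$ and $gy<y$.
So the curves of $c$ and $gc$ can be drawn to cross exactly once in $u\cup v$.
By planarity, the two cycles share a third vertex $w$.

Remove $e$ from both cycles.
We get two paths of length $k-1$ from $u$ to $v$ through $w$, with different first edges and different last edges.
The union of their parts from $u$ to $w$ contains a cycle, and so does the union of their parts from $w$ to $v$.
This gives $2k\le2(k-1)$, a contradiction.

\medskip
{\bf The case (b).}
Let $u$ lie over the hyperbolic block, which has fiber $F$ and monodromy $\varphi$.
Fix a hyperbolic metric on $F$ with geodesic boundary.
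For $g$ in the stabilizer of $u$, let $a_g$ be the common perpendicular of the lines $ge$ and $gx$ in $u$.

Suppose that $a_g$ crosses $a_{g'}$.
Then the four lines are distinct and interleaved.
By planarity, $gc$ and $g'c$ share a vertex other than $u$.
The shorter paths from $u$ to this vertex, one in each cycle, start with different edges.
Their union contains a cycle, so both have length exactly $k/2$.
Thus $k$ is even, and the vertex $w$ opposite to $u$ on $c$ satisfies
\begin{equation}\label{antipode}
gw=g'w\quad\text{whenever $a_g$ crosses $a_{g'}$.}
\end{equation}

Let $\alpha$ be the image of $a_1$ in $F$, and let $\alpha_j$ be the geodesic representative of $\varphi^j(\alpha)$.
Every lift of $\alpha_j$ is one of the arcs $a_g$.
Consider the vertices of the arc and curve graph of $F$ which can be made disjoint from $\alpha$.
If there are any, then some frontier component of a neighborhood of $\alpha$ is such a vertex, and all the others can be made disjoint from it.
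So they form a bounded set.

The orbits of $\varphi$ in this graph are unbounded \cite{MM}.
Hence, for some $j$, no vertex can be made disjoint from $\alpha\cup\alpha_j$.
Every frontier component of a neighborhood of $\alpha\cup\alpha_j$ then cuts off a disk, a half-disk or a boundary collar.
None of these regions can contain $\alpha$ or $\alpha_j$.
So $\alpha\cup\alpha_j$ is connected and carries $\pi_1(F)$, and its preimage in $u$ is connected.

In particular, $a_1$ and $a_d$ are joined by a chain of arcs $a_g$ in which consecutive arcs cross.
By (\ref{antipode}), $dw=w$.

If $k>2$, then $c$ and $dc$ contain paths of length $k/2-1$ from $v$ to $w$, starting with the different edges $y$ and $dy$.
This gives a cycle shorter than $c$.
If $k=2$, then $x=y$.
The Seifert fiber fixes every edge at $v$, so it fixes both $e$ and $x$.
This is impossible, since distinct cusp subgroups of the stabilizer of $u$ intersect trivially.
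\end{proof}

\section{The classification of homotopy ribbon doubles.}\label{secproof}
\begin{prop}\label{torus}
The knot $K'$ of Proposition~\ref{companion} is $T_{m,m+1}$.
\end{prop}
\begin{proof}
The outermost JSJ piece of a non-trivial knot exterior is hyperbolic, a composing space, a cable space or a torus knot exterior.
In the three Seifert cases the fiber slope is the meridian, $pq$ and $pq$ respectively.
Since $f$ has slope $n>0$, one of the following holds.
\begin{enumerate}
\item[(I)] $K'$ is non-trivial, and $f$ is not a Seifert fiber of its outermost piece. We put $J=K'$.
\item[(II)] $K'$ is the $(p,q)$-cable of a non-trivial fibered knot $J$, with winding number $p\ge2$ and $pq=n$.
\item[(III)] $K'=T_{p,q}$ with $p,q\ge1$ and $pq=n$. This includes the unknot $T_{1,n}$.
\end{enumerate}
In (II) and (III), $p$ and $q$ are coprime and distinct.

Let $Z$ be $Q$ in (I), the union of $Q$ and the cable space in (II), and $Q\cup E(K')$ in (III).
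It is a Seifert block with fiber $f$ and hyperbolic base.
Its boundary consists of two copies of $\Theta$, together with $\partial E(J)$ in (I) and (II).

In (I) and (II), $E(J)$ and its boundary are injective.
Whenever we apply Proposition~\ref{glue}, we cut $E(J)$ into its JSJ pieces.
These are blocks, since the JSJ tori are swept out by the reducing curves of the monodromy.
The subfamily of good tori will consist of the tori outside the interior of $E(J)$.

In (I), $\partial E(J)$ is good whenever the block on its other side is Seifert with fiber $f$ and hyperbolic base.
In (II) it is good even if that block is $\DD(2,2)$.
Indeed, $f$ has the non-integral slope $q/p$ on $\partial E(J)$.
On the other hand, the degeneracy slope of the outermost piece of a non-trivial fibered knot in $S^3$ is integral or meridional (\cite{Ga}, \cite[Section~4]{KR}).

\medskip
{\bf Step 1.}
{\it In (II), no sequence of compressions outside $E(J)$ yields a component $\DD(a_1,\dots,a_k)\cup E(J)$ with Seifert fiber $f$.
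In (I), none yields $\DD(m,m+1)\cup E(J)$ with Seifert fiber $f$.}

In (II), take such a component with all $a_i\ge2$ and $k$ minimal.
If $k\le1$, then the injective torus $\partial E(J)$ bounds a solid torus, which is absurd.
So $k\ge2$, and Proposition~\ref{glue} shows that $\DD(a_1,\dots,a_k)$ is not injective.
The curve given by Lemma~\ref{seifert} is not parallel to the boundary, because the boundary is injective.
Compressing its torus lowers $k$, a contradiction.

In (I), $\DD(1,2)$ is a solid torus, which is excluded in the same way.
For $m\ge2$ the base of $\DD(m,m+1)$ is hyperbolic, and all its essential curves are parallel to the boundary.
So this block is injective, contrary to Proposition~\ref{glue}.

\medskip
{\bf Step 2.}
{\it The torus $\Theta$ is not injective.}

Suppose that it is.
By (\ref{rel}), the Seifert fibers on its two sides have different slopes, so $\Theta$ is good.
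Proposition~\ref{glue}, applied to $M'$, shows that $Z$ is not injective.
All boundary tori of $Z$ are injective.
So Lemma~\ref{seifert} gives an essential curve which is not parallel to the boundary.

Such a curve exists only if the numbers of boundary circles and cone points of the base add up to four, and it then has two of them on each side.
Thus we are in (II), or in (III) with $p,q\ge2$.
Compress the vertical torus, and let $r$ be the order of the new cone points.

If both copies of $\Theta$ lie on one side of the curve, then the other side gives a component
$$\DD(p,r)\cup E(J)\qquad\text{or}\qquad\SP(p,q,r).$$
The first contradicts Step~1, and the second contradicts Lemma~\ref{sphere}.

Otherwise we obtain
$$\DD(p,r)\cup_\Theta\AN(r)\cup E(J)\qquad\text{or}\qquad\DD(p,r)\cup_\Theta\DD(q,r).$$
Here $r\ge2$, because $\Theta$ cannot bound a solid torus.
The displayed Seifert blocks have injective boundary, and all essential curves in their bases are parallel to the boundary.
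So they are injective, by Lemma~\ref{seifert}.
Since $p\ne q$, at most one of them is $\DD(2,2)$, and the others have hyperbolic base.
The torus $\Theta$ is still good.
This contradicts Proposition~\ref{glue}.

\medskip
{\bf Step 3.}
{\it We are in (III), and $\{p,q\}=\{m,m+1\}$.}

By Step~2 we can compress $M'$ along $\Theta$.
By (\ref{values}), the two filling slopes are $f_0-m\gamma_0$ and $f_0-(m+1)\gamma_{-1}$.
So the new cone points have orders $m$ and $m+1$.
In the three cases we obtain
$$\DD(m,m+1)\cup E(J),\quad\DD(m,m+1,p)\cup E(J),\quad\SP(m,m+1,p,q).$$
Step~1 excludes the first two.

Consider the third.
If one of the four orders is $1$, then Lemma~\ref{sphere} shows that two of them are $1$ and the other two are equal.
As $p\ne q$, this gives $m=1$ and $\{p,q\}=\{1,2\}$.

Otherwise the base is hyperbolic, and the model is not injective by (\ref{noembed}).
Compress the torus given by Lemma~\ref{seifert}.
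The four cone points split into two pairs, and each pair $a,b$ gives a planar model $\SP(a,b,r)$.
By Lemma~\ref{sphere}, $a=b$.
So $m$ is not paired with $m+1$, and $\{p,q\}=\{m,m+1\}$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Propositions~\ref{companion} and \ref{torus} show that (1) implies (2).

Assume (2), and put $T=T_{m,m+1}$.
There is a concordance from $T$ to $K$ in a homotopy $S^3\times I$ whose exterior is built from $E(T)$ with 1- and 2-handles.
Applying a satellite operation to it adds a product to the exterior, and so adds no handles.
We get concordances of the same kind from $D_+(T,n)$ to $D_+(K,n)$, and from $T\#-T$ to $K\#-T$.

The knots $D_+(T,n)$ and $T\#-T$ are ribbon.
Capping the concordances with ribbon disks gives disks in homotopy 4-balls whose exteriors have only handles of index at most two.
This proves (4).
For any such disk the knot group maps onto the group of the exterior, and the homotopy ball is homeomorphic to $B^4$ \cite{FQ}.
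Hence (2) implies (3), and (4) implies (1).

Finally assume (3).
Two parallel copies of a homotopy ribbon disk for a surgery curve bound a two-component link.
The group of this link maps onto the group of the exterior of the two disks.
The rest of the Seifert surface is a cobordism with a single saddle between the link and $D_+(K,n)$.
The exterior of this cobordism is obtained from that of $D_+(K,n)$ by attaching one 2-handle.
So the union of the cobordism and the two disks is a homotopy ribbon disk, which proves (1).
\hfill\qed

\end{document}
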